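\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\vp}{\operatorname{val}_p}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calC}{\mathcal{C}}
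\newcommand{\calX}{\mathcal{X}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\Ebar}{\overline{E}}
\newcommand{\phibar}{\overline{\varphi}}
\newcommand{\pscal}[1]{\langle #1 \rangle}
\newcommand{\bigO}{\mathrm{O}}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}

\title{Hecke $L$-values in the $\Zp^2$-extension at an inert prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve with complex multiplication by $K$, and let $p \geq 5$ be a good prime that is inert in $K$. We compute the $p$-adic valuations of the Hecke $L$-values of $E$ twisted by characters of the $\Zp^2$-extension of $K$: outside finitely many cosets in general, and for every character if $L(E,1)/\Omega$ is a $p$-adic unit. We deduce a growth formula for Tate--Shafarevich groups in this extension.
\end{abstract}


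\maketitle

\tableofcontents

\setlength{\baselineskip}{18pt}

\section*{Introduction}

In this paper, we determine the $p$-adic valuations of the central $L$-values of a CM elliptic curve along the $\Zp^2$-extension of its CM field, when $p$ is inert.

When $p$ splits, these values are interpolated by a bounded measure, and their valuations are governed by the theory of power series that underlies the class number formula of Cuoco and Monsky \cite{CM81}. When $p$ is inert, the $p$-adic $L$-function of Schneider and Teitelbaum \cite{ST01} is only a locally analytic distribution, and that theory does not apply. The formulas in the literature concern two $\Zp$-extensions. The cyclotomic one was treated by Kurihara \cite{Kur02}, Pollack \cite{Pol03} and Kobayashi \cite{Kob03}. The study of the anticyclotomic one was begun by Rubin \cite{Rub87a}. There, the valuations were found by Burungale, Kobayashi and Ota \cite{BKO25}, following their proof of Rubin's conjecture \cite{BKO21}; see also \cite{BHKO24} for the $\mu$-invariant and \cite{BKO} for Tate--Shafarevich groups. The recent papers \cite{BKNO26} and \cite{FL26} treat other primes, for the same two extensions.

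These two extensions account for fewer than $2p^n$ of the $p^{2n}$ characters of order dividing $p^n$. We deal with the two-variable family by constructing plus and minus series modulo $p$. Unlike their cyclotomic counterparts, they are not power series, but Laurent series whose exponents lie in a cone.

\subsection*{CM elliptic curves}
Let $E/\QQ$ be an elliptic curve with complex multiplication by the ring of integers $\OO_K$ of an imaginary quadratic field $K$. Let $\varphi$ be its Hecke character and let $\Omega \cdot \OO_K$ be the period lattice of a minimal model. Let $p \geq 5$ be a prime of good reduction that is inert in $K$, and let $\OO$ be the ring of integers of $K_p$. Fix embeddings of $\overline{\QQ}$ in $\mathbf{C}$ and $\Cp$, and normalize $\vp$ by $\vp(p)=1$.

The action on torsion points identifies $\Gal(K(E[p^\infty])/K)$ with $\OO^\times = \Delta \times \Gamma$, where $\Delta$ is the group of roots of unity and $\Gamma = 1+p\OO$. The fixed field of $\Delta$ is the $\Zp^2$-extension of $K$, and it is totally ramified at $p$. Let $K_n$ be its subfield with Galois group $\Gamma_n = \Gamma/\Gamma^{p^n}$.

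\subsection*{Twisted $L$-values}
All characters of $\Gamma$ in this paper have finite order. Such a character $\chi$ is anticyclotomic if and only if $\chi(1+p)=1$. The number $L(\phibar\chi,1)/\Omega$ is algebraic, and we let
\[ v(\chi) = \vp\left(\frac{L(\phibar\chi,1)}{\Omega}\right) \in \QQ \cup \{\infty\}. \]
Let $e_n = p^{n-1}(p-1)$ and $q_n = \lfloor p^n/(p+1) \rfloor$. In a statement that involves $n$, the sign $\pm$ is that of $(-1)^n$.

\subsection*{Main results}
Our first result holds for all $E$ and $p$ as above.

\begin{enonce*}{Theorem A}
If $\chi$ has order $p^n>1$, then $v(\chi) \geq -(n+1)/2 + q_n/e_n$.

Moreover, there exist $n_0 \geq 1$, elements $\gamma_1,\hdots,\gamma_s$ of $\Gamma \setminus \Gamma^p$ and $m_i^\pm \in \frac12 \ZZ_{\geq 0}$ with the following property. If $n \geq n_0$ and $\chi(\gamma_i)^{p^{n_0}} \neq 1$ for all $i$, then
\[ v(\chi) = -\frac{n+1}{2} + \frac{q_n+\lambda^\pm(\chi)}{e_n} + \sum_{i=1}^s m_i^\pm \cdot \vp(\chi(\gamma_i)-1), \]
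where $\lambda^\pm(\chi) \in \frac12 \ZZ$ depends only on the sign and on the kernel of $\chi^{p^{n-n_0}}$.
\end{enonce*}

In particular, along all but finitely many $\Zp$-extensions of $K$, we have $v(\chi) = -(n+1)/2 + (q_n+\lambda^\pm)/e_n$ for $n \gg 0$, with two constants $\lambda^\pm$. Theorem A does not say which extensions are left out. Our second result has no exceptions.

\begin{enonce*}{Theorem B}
Assume that $L(E,1)/\Omega$ is a $p$-adic unit. If $\chi$ has order $p^n>1$, then
\[ v(\chi) = -\frac{n+1}{2} + \begin{cases} q_n/e_n & \text{if $n$ is odd,} \\ (q_n-1)/e_n + \vp(\chi(1+p)-1) & \text{if $n$ is even.} \end{cases} \]
In particular, $L(\phibar\chi,1)=0$ if and only if $\chi$ is anticyclotomic and $n$ is even.
\end{enonce*}

If $L(E,1) \neq 0$, the hypothesis holds for all but finitely many inert primes. For $y^2=x^3-x$, it holds for all $p \equiv 3 \bmod 4$ with $p \geq 7$. For cyclotomic $\chi$, Theorem B is Kurihara's formula.

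\begin{enonce*}{Theorem C}
The corank of $\Sel_{p^\infty}(E/K_n)$ is $\bigO(p^n)$, and uniformly in $n \geq 1$ and $m \geq 9n$,
\[ \log_p \# \Sha(E/K_n)[p^m] = \frac{2p}{p^2-1} \cdot p^{2n} + \bigO(m p^n). \]
If $L(E,1)/\Omega$ is a $p$-adic unit, then the quotient of $\Sha(E/K_n)[p^\infty]$ by its maximal divisible subgroup has order $p^{s_n}$ with $s_n = 2p^{2n+1}/(p^2-1) + \bigO(np^n)$.
\end{enonce*}

Without the unit hypothesis, $\Sha(E/K_n)[p^\infty]$ has $\bigO(p^n)$ cyclic factors of order greater than $p^{9n}$, and we do not bound their orders.

We now describe the proofs. The products $L(\phibar\chi,1) L(\phibar\chi^{-1},1)$ are interpolated by Mazur--Tate elements $\theta_n \in \OO[\Gamma_n]$ that satisfy a three term relation. In one variable, such a relation forces $\theta_n$ to vanish to high order modulo $p$. In two variables, the kernel of $\OO[\Gamma_{n}] \to \OO[\Gamma_{n-1}]$ is not principal, and this argument breaks down. Its replacement is Theorem \ref{cone}, which confines the monomials of $\theta_n \bmod p$ to a cone. To prove it, we describe the invariant differential operators on the formal group of $E$ by Cartier duality. This technique is due to Katz \cite{Kat81}, and we use it in the form given in \S 3 of \cite{AB24} and \S 3 of \cite{Ber25}. We also use Sinnott's independence argument \cite{Sin84}, as adapted to elliptic curves in \cite{Gil85} and \cite{Sch87}, and, for Theorem C only, Rubin's main conjecture \cite{Rub91}.

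\subsection*{AI disclosure}
This paper was written by an AI system.

\section{Preliminaries}

Let $q=p^2$, $\pi=-p$ and $k=\OO/p$. We have $\varphi(p\OO_K)=\pi$, and the formal group $G$ of $E$ over $\OO$ is a Lubin--Tate group for $\pi$. Choose a coordinate $Z$ such that $[\pi](Z) = \pi Z+Z^q$, so that $[\zeta](Z) = \zeta Z$ for $\zeta \in \Delta$. Choose points $\omega_n$ of order $p^{n+1}$ such that $[\pi](\omega_{n+1})=\omega_n$. Let $\calR = \OO\dcroc{Z^{q-1}}$ be the ring of $\Delta$-invariant series, and define $\psi$ by
\[ (\psi f)([\pi](Z)) = \frac{1}{\pi} \sum_{\omega \in G[p]} f(Z \oplus \omega). \]

\begin{lemm}
\label{psi}
The operator $\psi$ preserves $\OO\dcroc{Z}$ and maps $\calR$ onto $\calR$. If $f \in \OO\dcroc{Z}$, then $(\psi^n f)(0)$ is congruent modulo $p$ to the coefficient of $Z^{q^n-1}$ in $f$.
\end{lemm}

\begin{proof}
The $Z \oplus \omega$ are the roots of $X^q+\pi X-[\pi](Z)$. Newton's formulas give $\psi(1)=\pi$, $\psi(Z^i)=0$ for $0<i<q-1$, and $\psi(Z^{q-1})=1-q$. Every $f$ can be written as $\sum_{i<q} Z^i f_i([\pi](Z))$, and then $\psi f = \pi f_0+(1-q) f_{q-1}$. The lemma follows.
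\end{proof}

We identify the additive group $\OO$ with $\Gamma$ by $b \mapsto \exp(\pi b)$. The elements of $k\dcroc{\Gamma}$ are then $k$-valued measures on $\OO$, and we write $\delta_b$ for the Dirac measure at $b$. Let
\[ x_0 = -\sum_{\zeta \in \Delta} \zeta^{-1} \delta_\zeta \quad\text{and}\quad x_1 = -\sum_{\zeta \in \Delta} \zeta^{-p} \delta_\zeta. \]
If $\zeta \in \Delta$, the automorphism $\delta_b \mapsto \delta_{\zeta b}$ multiplies $x_0$ by $\zeta$ and $x_1$ by $\zeta^p$. A surjective homomorphism $\alpha : \Gamma \to \Zp$ gives a map $\alpha : k\dcroc{\Gamma} \to k\dcroc{T}$, defined by $\gamma \mapsto (1+T)^{\alpha(\gamma)}$. Let $\ord$ denote the $T$-adic valuation.

\begin{lemm}
\label{coord}
We have $k\dcroc{\Gamma} = k\dcroc{x_0,x_1}$ and $k[\Gamma_n] = k[x_0,x_1]/(x_0^{p^n},x_1^{p^n})$. The sum in $k[\Gamma_{n+1}]$ of the elements of $\ker(\Gamma_{n+1} \to \Gamma_n)$ belongs to $k^\times \cdot (x_0x_1)^{p^n(p-1)}$. For every $\alpha$, we have $\ord \alpha(x_0) = \ord \alpha(x_1)=1$.
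\end{lemm}

\begin{proof}
Let $\MM$ be the maximal ideal of $k\dcroc{\Gamma}$. The isomorphism $\MM/\MM^2 \to k^2$ given by $\delta_b-1 \mapsto (b,b^p)$ sends $x_0,x_1$ to the standard basis. The kernel of $k\dcroc{\Gamma} \to k[\Gamma_n]$ is generated by the $p^n$-th powers of the elements of $\MM$. This proves the first claim. The group algebra of $\ker(\Gamma_{n+1} \to \Gamma_n)$ is generated by $x_0^{p^n}$ and $x_1^{p^n}$, and both elements in the second claim span its socle. Finally, there is a $c \in k^\times$ such that $\alpha(b) \equiv cb+c^pb^p \bmod p$, and then $\alpha(x_0) \equiv cT$ and $\alpha(x_1) \equiv c^pT \bmod T^2$.
\end{proof}

\begin{defi}
If $f,h \in \calR$, $\gamma \in \Gamma$ and $n \geq -1$, let
\[ \Theta_n(f,h)(\gamma) = \frac{1}{\pi^{n+1}} \sum_{\omega \in G[p^{n+1}]} f([\gamma](\omega)) h(\omega) = \psi^{n+1}\big((f \circ [\gamma]) \cdot h\big)(0) \in \OO. \]
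If $n \geq 0$, let $\theta_n(f,h) = \sum_{\gamma \in \Gamma_n} \Theta_n(f,h)(\gamma) \cdot \gamma \in \OO[\Gamma_n]$. If $\chi$ has order $p^n>1$, let $S_\chi(f) = \sum_{\gamma \in \Gamma_n} \chi(\gamma) f([\gamma](\omega_n))$.
\end{defi}

\begin{lemm}
\label{values}
If $\chi$ has order $p^n>1$, then $\chi(\theta_n(f,h)) = (q-1) \pi^{-n-1} S_\chi(f) S_{\chi^{-1}}(h)$, and $\vp(S_{\chi^{-1}}(h)) = \vp(S_\chi(h))$.
\end{lemm}

\begin{proof}
If $\omega \in G[p^n]$, then $\gamma \mapsto f([\gamma](\omega))$ factors through $\Gamma_{n-1}$, so that $\omega$ does not contribute to $\chi(\theta_n)$. The other points are the $[\zeta\gamma'](\omega_n)$ with $\zeta \in \Delta$ and $\gamma' \in \Gamma_n$, and summing over them gives the formula. An automorphism of $\overline{K}_p/K_p$ that inverts the $p^n$-th roots of unity sends $S_\chi(h)$ to $S_{\chi^{-1}}(h)$ times a root of unity.
\end{proof}

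\begin{lemm}
\label{trace}
If $n \geq -1$, the coefficient of $\gamma$ in the image of $\theta_{n+2}(f,h)$ in $\OO[\Gamma_{n+1}]$ is
\[ \pi \Theta_{n+1}(f,h)(\gamma) + \pi \Theta_{n+1}(\psi f,\psi h)(\gamma) - \Theta_n(\psi f,\psi h)(\gamma). \]
\end{lemm}

\begin{proof}
Consider the sum of the $f([\gamma'](\omega))$ over the $\gamma' \in \Gamma_{n+2}$ above $\gamma$. If $\omega \in G[p^{n+2}]$, it is $q f([\gamma](\omega))$, and these points give the first term. If $\omega$ has order $p^{n+3}$, it is $\pi (\psi f)([\pi\gamma](\omega))$. We multiply this last expression by $\pi^{-n-3}h(\omega)$, sum it over $G[p^{n+3}]$, and subtract its sum over $G[p^{n+2}]$. This gives the other two terms.
\end{proof}

\section{The covariant bialgebra modulo $p$}

Fix $n \geq 1$. Let $U_n$ be the $k$-linear dual of the Hopf algebra $k[Z]/Z^{q^n}$ of $G[p^n]_k$, and let $\{u_m\}_{0 \leq m<q^n}$ be the basis dual to the $Z^m$.

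\begin{lemm}
\label{product}
If $0<m_i<q^n$ and $\sum_i p^{-1-\vp(m_i)} \geq 1$, then $\prod_i u_{m_i}=0$ in $U_n$.
\end{lemm}

\begin{proof}
The Cartier dual of $G$ is a formal group of dimension $1$ and height $2$ (\S 2.3 of \cite{Tat67}), so that $U_n \simeq k[y]/y^{q^n}$. If $j \leq 2n$, the powers of $Z^{p^j}$ span a Hopf subalgebra of dimension $q^n/p^j$. Its orthogonal is an ideal of $U_n$ of that codimension, and is therefore generated by $y^{q^n/p^j}$. This ideal contains $u_m$ if $j=\vp(m)+1$.
\end{proof}

\begin{rema}
Compare with the Newton polygon in Proposition 1.6 of \cite{Ber25}, and with the valuation on the covariant bialgebra in \S 4 of ibid.
\end{rema}

Let $r=(3p+2)/(p+2)$, so that $1<r<\min(3,p/2)$ since $p \geq 5$. In the rest of this section, one of $x_0,x_1$ is given weight $1$ and the other one weight $r$. Every statement holds for both choices. The degree $\deg g$ of a locally constant function $g : \OO \to k$ is the largest weight of a monomial $\mu = x_0^ax_1^b$ such that $\mu(g) \neq 0$.

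\begin{prop}
\label{additive}
If $f,h \in \calR$, then the function $t \mapsto \Theta_n(f,h)(1+\pi t) \bmod p$ has degree less than $(1+r)p^{n+1}/(p+1)$.
\end{prop}

\begin{proof}
The map $t \mapsto \sum_m u_m \cdot [t](W)^m$ is a homomorphism from $\OO/p^n$ to the units of $U_n[W]/W^{q^n}$. It extends to a ring homomorphism $\mathcal{F} : k\dcroc{\Gamma} \to U_n[W]/W^{q^n}$, and
\[ \mathcal{F}(x_0) = \sum_{m \equiv 1 \bmod q-1} u_m W^m, \qquad \mathcal{F}(x_1) = \sum_{m \equiv p \bmod q-1} u_m W^m. \]
By Lemma \ref{psi}, our function is the coefficient of $Z^{q^{n+1}-1}$ in $h(Z) f(Z \oplus [t](Z^q))$. It is therefore a linear combination of coefficients of the series $[t](W)^m \bmod W^{q^n}$, and it is killed by $\ker \mathcal{F}$. It remains to bound the weight of $x_0^ax_1^b$ when $\mathcal{F}(x_0^ax_1^b) \neq 0$.

In this case, Lemma \ref{product} provides positive integers $m_1,\hdots,m_{a+b}$, of which $a$ are congruent to $1$ and $b$ to $p$ modulo $q-1$, such that $\sum p^{-1-\vp(m_i)}<1$ and $\sum m_i/q^n<1$. Take $e \in \{n-1,n\}$. We multiply these inequalities by $p^{e+1}$ and $p^{2n-e}$ and add them, to get
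\[ \sum_i \left( p^{e-\vp(m_i)} + m_i/p^e \right) < p^n(p+1). \]
Every term is at least $2$. A term is at least $p+1/p$ if $\vp(m_i) \neq e$. This also holds if $\vp(m_i)=e$ and $m_i \equiv p^{e+1} \bmod q-1$, since then $m_i/p^e \geq p$. The two values of $e$ therefore give
\[ 2a+(p+1/p)b<p^n(p+1) \quad\text{and}\quad (p+1/p)a+2b<p^n(p+1). \]
Since $1<r<(p+1/p)/2$ and $2+p+1/p=(p+1)^2/p$, suitable convex combinations show that $a+rb$ and $ra+b$ are less than $(1+r)p^{n+1}/(p+1)$.
\end{proof}

We now pass from $1+\pi t$ to $\exp(\pi b)$. Let $\varepsilon(b) = (\exp(\pi b)-1)/\pi$.

\begin{lemm}
\label{exp}
If $g : \OO \to k$ is locally constant, then $\deg(g \circ \varepsilon) \leq \deg g$.
\end{lemm}

\begin{proof}
We first show that $\deg(gg') \leq \deg g+\deg g'$. It is enough to check that every monomial of the coproduct of $x_i$ has at least the weight of $x_i$. This is clear for a monomial that involves $x_i$. A monomial that only involves $x_{1-i}$ has total degree congruent to $p$ modulo $q-1$, by $\Delta$-equivariance, and $p>r$.

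A continuous map $\OO \to k\dcroc{\Gamma}$ can be written as $b \mapsto \sum_\mu g_\mu(b) \mu$, where $\mu$ runs through the monomials. Call it tame if $\deg g_\mu$ is at most the weight of $\mu$ for all $\mu$. By the above, the tame maps form a ring, which is closed under uniform limits. The map $b \mapsto \delta_b = \sum_\mu d_\mu(b) \mu$ is tame, because the $d_\mu$ are dual to the monomials. Since $g = \sum_\mu \mu(g) d_\mu$, it is enough to prove that $b \mapsto \delta_{\varepsilon(b)}$ is tame.

We have $\delta_{\varepsilon(b)} = \delta_b \cdot \prod_{i \geq 2} \delta_{\pi^{i-1}b^i/i!}$. Fix $i \geq 2$ and let $j=i-1-\vp(i!)$. We have $p^j \geq ri$: if $i=2$ this says that $p \geq 2r$, and if $i \geq 3$ then $p^j \geq 5^{3(i-1)/4} \geq 3i$. Let $b_1,b_2$ be a $\Zp$-basis of $\OO$ and write $\pi^{i-1}b^i/i! = p^j(P_1(b)b_1+P_2(b)b_2)$. The $P_l$ are polynomials over $\Zp$ of degree at most $i$ in the coordinates of $b$. The $i$-th factor is the product over $l=1,2$ of
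\[ \sum_{m \geq 0} \binom{P_l(b)}{m} (\delta_{b_l}-1)^{mp^j}. \]
The binomial coefficient is an integer-valued polynomial of total degree at most $im$. It is killed by $\MM^{im+1}$, so its degree in our sense is at most $rim \leq mp^j$. The monomials of $(\delta_{b_l}-1)^{mp^j}$ have weight at least $mp^j$. Hence every factor is tame.
\end{proof}

\begin{theo}
\label{cone}
If $f,h \in \calR$ and if $x_0^{q_n+i} x_1^{q_n+j}$ occurs in $\theta_n(f,h) \bmod p$, then
\[ (p+2)(i+j)+2p\min(i,j) > \begin{cases} -4 & \text{if $n$ is odd,} \\ -4p & \text{if $n$ is even.} \end{cases} \]
\end{theo}

\begin{proof}
Write $\theta = \theta_n(f,h) \bmod p$ as $\sum_b g(b) \delta_b$. Let $I$ be the ideal of $k\dcroc{\Gamma}$ generated by the monomials of weight at least $(1+r)p^{n+1}/(p+1)$. By Proposition \ref{additive} and Lemma \ref{exp}, $\mu(g)=0$ for all $\mu \in I$. Since $I$ is stable under $\delta_b \mapsto \delta_{-b}$, the coefficient of $\delta_0$ vanishes on the ideal $I\theta$ of $k[\Gamma_n]$. Hence $I \theta=0$.

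Let $N=p^n-1-q_n$. The product of $\theta$ by $x_0^{N-i}x_1^{N-j}$ involves $(x_0x_1)^{p^n-1}$, so that $x_0^{N-i}x_1^{N-j} \notin I$. We have $N=(p^{n+1}-c)/(p+1)$, where $c=1$ if $n$ is odd and $c=p$ if $n$ is even. Therefore $i+rj$ and $ri+j$ are greater than $-(1+r)c/(p+1) = -4c/(p+2)$. We multiply by $p+2$ to conclude.
\end{proof}

\section{The plus and minus series}

A tower is a sequence $\bff=(f_m)_{m \geq 0}$ of elements of $\calR$ such that $\psi f_{m+1}=f_m$. An element $F \in \calR^{\psi=1}$ gives a constant tower, that we also denote by $F$. If $\bff$ and $\bfh$ are two towers, let $\theta_n = \theta_n(\bff,\bfh) = \theta_n(f_{\lfloor n/2 \rfloor},h_{\lfloor n/2 \rfloor})$.

\begin{prop}
\label{series}
There exist constants $\kappa_n \in k^\times$, with $\kappa_0=\kappa_1=1$, and two formal series $\calL^\pm = \calL^\pm(\bff,\bfh) = \sum_{i,j \in \ZZ} c^\pm_{i,j} x_0^i x_1^j$ over $k$, such that for all $n \geq 0$
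\[ \theta_n \equiv \kappa_n (x_0x_1)^{q_n} \calL_n \bmod p, \quad\text{where}\quad \calL_n = \sum_{-q_n \leq i,j<p^n-q_n} c^\pm_{i,j} x_0^i x_1^j. \]
In addition:
\begin{enumerate}
\item all the terms of $\calL^\pm$ have total degree $i+j \geq 0$;
\item the part of total degree $0$ of $\calL^-$ is constant, and that of $\calL^+$ is a linear combination of $x_0/x_1$, $1$ and $x_1/x_0$;
\item all the terms of $\calL^\pm-\calL_n$ have total degree at least $q_n$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $q_{n+2}=q_n+p^n(p-1)$. By Lemmas \ref{trace} and \ref{coord}, the image of $\theta_{n+2}$ in $k[\Gamma_{n+1}]$ is $(x_0x_1)^{q_{n+2}-q_n} \theta_n$ times a nonzero constant, which we take to be $\kappa_{n+2}/\kappa_n$. Define Laurent polynomials $\calL_n$, with exponents in the stated range, by the displayed congruence. Since $p^{n+1}-q_{n+2}=p^n-q_n$, the sum of the terms of $\calL_{n+2}$ with $i,j<p^n-q_n$ is $\calL_n$. The coefficients of the $\calL_n$ therefore stabilize, and this defines $\calL^\pm$.

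Suppose that $c^\pm_{i,j} \neq 0$ with $(i,j) \neq (0,0)$, and let $d=i+j$. If $d \leq 0$, then $\min(i,j) \leq -1$. By Theorem \ref{cone}, the sign is then $+$ and $i,j \geq -1$, so that the term occurs in $\calL_2$. The terms of $\calL_2$ with $i,j \leq 0$ add up to the constant $\calL_0$. Hence $(i,j)$ is $(1,-1)$ or $(-1,1)$, which proves (1) and (2). For any $d \geq 0$, Theorem \ref{cone} gives $\min(i,j) \geq -d-1$, and so $\max(i,j) \leq 2d+1$. Since $3q_n \leq p^n$, this implies (3).
\end{proof}

There are finitely many terms in each total degree. By (1) and Lemma \ref{coord}, we can therefore define $\alpha(\calL^\pm) \in k\dcroc{T}$ for every surjective $\alpha : \Gamma \to \Zp$. Its valuation only depends on the class of $\alpha$ modulo $\Zp^\times$. Let $\PP \simeq \PP^1(\Zp)$ be the set of these classes. Every character of order $p^n$ is of the form $\eta^\alpha$, where $\eta$ is a primitive $p^n$-th root of unity.

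\begin{lemm}
\label{evaluate}
If $\chi=\eta^\alpha$ has order $p^n>1$, let $d(\chi) = e_n \vp(\chi(\theta_n))-2q_n$.
\begin{enumerate}
\item The numbers $d(\chi)$ and $\ord \alpha(\calL_n)$ are either equal, or both at least $e_n-2q_n$.
\item The numbers $d(\chi)$ and $\ord \alpha(\calL^\pm)$ are either equal, or both at least $q_n$.
\end{enumerate}
In particular, $d(\chi) \geq 0$.
\end{lemm}

\begin{proof}
We have $\OO[\eta]/p = k[T]/T^{e_n}$ with $T=\eta-1$, and the image of $\chi(\theta_n)$ in this ring is a unit times $T^{2q_n} \alpha(\calL_n)$. This proves (1), and (2) follows from (3) of Proposition \ref{series} since $3q_n \leq e_n$.
\end{proof}

\section{Valuations of resolvents}
\label{resolvents}

Let $\sigma,\tau$ be a basis of $\Gamma$, and let $T=\sigma-1$ and $Y=(\tau-\tau^{-1})/T$. We have $k\dcroc{\Gamma} = k\dcroc{T,TY} \subset k\dcroc{T,Y}$. By Lemma \ref{coord}, $x_0/T$ and $x_1/T$ are units of $k\dcroc{T,Y}$, and $w = x_1/x_0 \bmod T$ is a nonconstant fractional linear function of $Y$. We can therefore view $\calL^\pm$ and $\calL_n$ as elements of $k\dcroc{T,Y}$.

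If $t \in p\Zp$, define $\alpha_t$ by $\alpha_t(\sigma)=1$ and $\alpha_t(\tau)=t$. The $\alpha_t$ form a residue disk of $\PP$, and every residue disk arises in this way for some basis. The map $\alpha_t$ is given by $Y \mapsto Y_t = ((1+T)^t-(1+T)^{-t})/T$, and
\begin{equation}
\label{distance}
\ord(Y_t-Y_{t'}) = p^{\vp(t-t')}-1.
\end{equation}

\begin{lemm}
\label{zeroes}
If $\calL^\pm \neq 0$, then $\alpha(\calL^\pm)=0$ for only finitely many $\alpha \in \PP$. If $\gamma_1,\hdots,\gamma_s$ generate the kernels of these $\alpha$, there are integers $l_i \geq 1$ such that
\[ \alpha \mapsto \ord \alpha(\calL^\pm) - \sum_{i=1}^s l_i \cdot p^{\vp(\alpha(\gamma_i))} \]
extends to a locally constant function $\PP \to \ZZ$.
\end{lemm}

\begin{proof}
It is enough to work on one residue disk. If $x_0^d P(x_1/x_0)$ is the part of $\calL^\pm$ of lowest total degree, then $\calL^\pm/x_0^d \equiv P(w) \not\equiv 0 \bmod T$. By Weierstrass preparation, $\calL^\pm$ is a unit times $T^d \prod_\beta (Y-\beta)$, for finitely many $\beta$ algebraic over $k(\!(T)\!)$. If $\beta$ is not one of the $Y_t$, then $t \mapsto \ord(Y_t-\beta)$ is finite and locally constant. If $\beta=Y_{t'}$, we use (\ref{distance}), and the fact that $\alpha_t$ takes the value $t-t'$ on the generator $\tau\sigma^{-t'}$ of $\ker \alpha_{t'}$.
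\end{proof}

\begin{prop}
\label{nonzero}
If $F \in \calR^{\psi=1}$ is nonzero modulo $p$, then $\calL^+(F,F)$ and $\calL^-(F,F)$ are both nonzero.
\end{prop}

\begin{proof}
Fix a sign. Suppose that $Z^i$ occurs in $F \bmod p$, and choose $N$ of the corresponding parity such that $i<q^{N+1}$. Let $h=Z^{q^{N+1}-1-i} \in \calR$. By Lemma \ref{psi}, $\Theta_N(F,h)(1)$ is a unit, and there is a tower $\bfh$ such that $h_{\lfloor N/2 \rfloor}=h$. Hence $\calL^\pm(F,\bfh) \neq 0$, and by Lemma \ref{zeroes} there is an $\alpha$ for which $d=\ord \alpha(\calL^\pm(F,\bfh))$ is finite.

Let $\chi=\eta^\alpha$ have order $p^n$, where $n \equiv N \bmod 2$ and $q_n>2d$. Lemmas \ref{values} and \ref{evaluate} give
\[ \vp(\chi(\theta_n(F,F))) = 2\vp(\chi(\theta_n(F,\bfh))) - \vp(\chi(\theta_n(\bfh,\bfh))) \leq (2q_n+2d)/e_n. \]
By Lemma \ref{evaluate} again, $\ord \alpha(\calL^\pm(F,F)) \leq 2d$.
\end{proof}

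\begin{coro}
\label{local}
If $F \in \calR^{\psi=1}$ is nonzero modulo $p$, then the statement of Theorem A holds with $\vp(S_\chi(F))-n-1$ in place of $v(\chi)$.
\end{coro}

\begin{proof}
Take $\bff=\bfh=F$ and $\chi=\eta^\alpha$. By Lemma \ref{values},
\begin{equation}
\label{half}
\vp(S_\chi(F))-n-1 = -\frac{n+1}{2} + \frac{q_n+d(\chi)/2}{e_n},
\end{equation}
and $d(\chi) \geq 0$. Let $\gamma_1,\hdots,\gamma_s$ be the elements that Lemma \ref{zeroes} attaches to either of $\calL^+$ and $\calL^-$. If $\chi(\gamma_i)$ has order $p^m>1$, then $p^{\vp(\alpha(\gamma_i))} = p^{n-m} = e_n \vp(\chi(\gamma_i)-1)$. Under the conditions of Theorem A, we therefore have $\ord \alpha(\calL^\pm) \leq C p^{n-n_0}$, where $C$ only depends on $F$. If $n_0$ is large enough, this is less than $q_n$, so that $d(\chi)=\ord \alpha(\calL^\pm)$. We can also assume that the two locally constant functions of Lemma \ref{zeroes} factor through $\PP^1(\ZZ/p^{n_0})$. The formula then follows from (\ref{half}).
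\end{proof}

\section{Hecke $L$-values}
\label{hecke}

Let $f_E$ be a generator of the conductor of $\varphi$. It is prime to $p$, and it is not a unit. The map $\mathfrak{b} \mapsto \varphi(\mathfrak{b})$ is a bijection from the ideals prime to $f_E$ to the elements of $\OO_K$ whose class lies in a certain subgroup $\Sigma$ of $(\OO_K/f_E)^\times$, and $(\OO_K/f_E)^\times = \OO_K^\times \times \Sigma$. Let $E_1(z)$ be the value at $s=1$ of the analytic continuation of $\sum_{l \in \Omega\OO_K} \overline{(z+l)} \, |z+l|^{-2s}$. Choose $a \in \ZZ$ such that $a \equiv 1 \bmod 6f_E$ and $a \not\equiv 0,1 \bmod p$, and let
\[ H(z) = \sum_{c \in \Sigma} E_1(z+c\Omega/f_E), \qquad R(z) = a^2 H(z)-aH(az). \]
We use the following classical facts, see \S 7 of \cite{Rub99}. There is a rational function $\Lambda_a \in K(E)$ such that $d\log \Lambda_a/dz = 12R$. Its expansion at the origin belongs to $\OO\dcroc{Z}^\times$, and $\prod_{\omega \in E[p]} \Lambda_a(P+\omega) = \Lambda_a(\pi P)$. Its divisor is
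\[ 12 \sum_{c \in \Sigma} \Big( a^2 [-c\Omega/f_E] - \sum_{Q \in E[a]} [Q-c\Omega/f_E] \Big). \]
Hence $R$ has an expansion $R(Z) \in \OO\dcroc{Z}^{\psi=1}$. From now on, $F = \sum_{\zeta \in \Delta} R(\zeta Z) \in \calR^{\psi=1}$.

\begin{prop}
\label{interp}
We have $F(0) = (q-1) f_E (a^2-a) L(E,1)/\Omega$. If $\chi$ has order $p^n>1$, and is extended trivially to $\Delta$, then for some $\gamma \in \Gamma$ that depends only on $n$,
\[ \pi^{-n-1} S_\chi(F) = \chi(\gamma) \cdot f_E \cdot (a^2-a\chi(a)^{-1}) \cdot L(\phibar\chi,1)/\Omega. \]
In particular, $v(\chi) = \vp(S_\chi(F))-n-1$.
\end{prop}

\begin{proof}
We have $H(0)=f_E L(\phibar,1)/\Omega$, which gives the first claim. Let $z_n=t\Omega/\pi^{n+1}$, where $tf_E \equiv 1 \bmod p^{n+1}$. Since $\pi \in \Sigma$, the Chinese remainder theorem shows that for $b \in (\OO_K/p^{n+1})^\times$, $H(bz_n)$ is the value at $s=1$ of
\[ \frac{f_E \pi^{n+1}}{\Omega} \sum_{\varphi(\mathfrak{b}) \equiv b \bmod p^{n+1}} \frac{\phibar(\mathfrak{b})}{\mathrm{N}\mathfrak{b}^s}. \]
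The Artin symbol of $\mathfrak{b}$ acts on $E[p^\infty]$ by $\varphi(\mathfrak{b})$. Therefore $\pi^{-n-1}\sum_b \chi(b) R(bz_n) = f_E (a^2-a\chi(a)^{-1}) L(\phibar\chi,1)/\Omega$. Replacing $z_n$ by $\omega_n$ multiplies the sum by some $\chi(\gamma)$. Finally, $a^2-a\chi(a)^{-1}$ is a unit by the choice of $a$.
\end{proof}

The next proposition is proved by the method of \cite{Sin84}, \cite{Gil85} and \cite{Sch87}. We give the details since the reduction $\Ebar/\overline{k}$ of $E$ is supersingular.

\begin{prop}
\label{sinnott}
The series $F$ is nonzero modulo $p$.
\end{prop}

\begin{proof}
Let $R' = \sum_{u \in \OO_K^\times} R \circ u$. The cosets $u\Sigma$ are disjoint, and $E[af_E]$ injects into $\Ebar$. The reductions of the $R \circ u$ therefore have disjoint sets of poles, which are nonempty since some residues of $R \, dz$ are $-1$. Hence the reduction of $R'$ has a pole.

Let $\beta_1,\hdots,\beta_d$ be a basis of the $\OO_K$-submodule of $\OO$ generated by $\Delta$, and consider $\iota = ([\beta_1],\hdots,[\beta_d]) : G_{\overline{k}} \to \Ebar^d$. The Zariski closure of its image is integral and stable under the group operations, so it is an abelian subvariety. If it is not $\Ebar^d$, it is killed by a nonzero homomorphism $(a_1,\hdots,a_d) : \Ebar^d \to \Ebar$, and $\sum a_i \beta_i=0$ in $\End(G_{\overline{k}})$. However $\End(\Ebar) \otimes_{\OO_K} \OO = \End(\Ebar) \otimes \Zp$ injects into $\End(G_{\overline{k}})$, and $\End(\Ebar)$ is a free right $\OO_K$-module. This contradicts the independence of the $\beta_i$. Hence $\iota$ has dense image.

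Let $\zeta$ run through representatives of $\Delta/\OO_K^\times$, and write $[\zeta] = l_\zeta \circ \iota$ where $l_\zeta : \Ebar^d \to \Ebar$ has coefficients in $\OO_K$. Modulo $p$, $F$ is the pullback by $\iota$ of $\sum_\zeta R' \circ l_\zeta$. The polar locus of $R' \circ l_\zeta$ is a nonempty union of translates of $\ker l_\zeta$. Since $\Delta \cap K = \OO_K^\times$, no two of the $l_\zeta$ are proportional over $K$, so these polar loci have no common component. The sum is therefore nonzero, and so is its pullback.
\end{proof}

Theorem A now follows from Corollary \ref{local} and Propositions \ref{interp} and \ref{sinnott}.

For Theorem B, we need the functional equation. Let $\ast$ be the involution $\gamma \mapsto \overline{\gamma}^{-1}$ of $\Gamma$, extended linearly to the group algebras. It exchanges $x_0$ and $-x_1$, and $\chi^\ast=\chi$ if and only if $\chi$ is anticyclotomic. Since $E$ is defined over $\QQ$, we have $L(\phibar\chi,1) = W(\chi) L(\phibar\chi^\ast,1)$. If $\chi$ has order $p^n>1$, the root number $W(\chi)$ is the product of $(-1)^{n+1}$, of the root number $W(E)$ of $E/\QQ$, of the value of $\chi$ at a fixed ideal, and of a normalized Gauss sum. Hence $W(\chi)W(\chi^{-1})=1$. If in addition $\chi$ is anticyclotomic, then $W(\chi) = (-1)^{n+1} W(E)$, see \cite{Gre83} and \cite{Rub87a}.

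\begin{lemm}
\label{symmetry}
The elements $\theta_n(F,F)$, and the corresponding $\calL_n$, are fixed by $\ast$.
\end{lemm}

\begin{proof}
By Lemma \ref{trace} and induction on $n$, it is enough to show that $\chi(\theta_n)=\chi^\ast(\theta_n)$ when $\chi$ has order $p^n>1$. This follows from Lemma \ref{values} and Proposition \ref{interp}, since $W(\chi)W(\chi^{-1})=1$ and $\chi^\ast(a)=\chi(a)^{-1}$. The claim for $\calL_n$ follows because $\ast$ fixes $x_0x_1$ and preserves the range of exponents.
\end{proof}

\begin{proof}[Proof of Theorem B]
By hypothesis, $F(0)$ is a unit and $W(E)=1$. Write $\chi=\eta^\alpha$. By (\ref{half}), we have to compute $d(\chi)$.

Lemma \ref{trace} with $n=-1$ gives $c^-_{0,0} = -F(0)^2 \neq 0$ in $k$. If $n$ is odd, $\alpha(\calL_n)$ is then a unit by Proposition \ref{series}, and $d(\chi)=0$.

Now let $n \geq 2$ be even. By Lemma \ref{psi}, $F \equiv F(0)(1+Z^{q-1}+\cdots) \bmod p$, so that $c^+_{0,0} = \psi(F^2)(0) = 2F(0)^2 \neq 0$ in $k$. We use the coordinates $T,Y$ of \S \ref{resolvents}, with $\tau=1+p$ and $\sigma^\ast=\sigma$. Since $T^\ast=T$ and $Y^\ast=-Y$, Lemma \ref{symmetry} gives
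\[ \calL_n = A(T)+Y^2 B(T,Y). \]
The anticyclotomic characters of order $p^n$ have root number $-1$, so they kill $\theta_n$. This proves the theorem for these characters. By Lemma \ref{evaluate} applied to $\alpha_0$, it also shows that
\[ \ord A \geq e_n-2q_n > 2p^{n-1}. \]
Modulo $T$, we have $\calL_n = P(w)/w$, where $P$ is a polynomial of degree at most $2$, and $P \neq 0$ because $c^+_{0,0} \neq 0$. Since $A(0)=0$, $P$ has a zero of order at least $2$ at $w(0)$. Hence $B$ is a unit, and $P$ has no other zero.

Let $p^m>1$ be the order of $\chi(\tau)$. If $m=n$, then $\alpha$ lies outside the residue disk of $\alpha_0$, so that $\alpha(x_1/x_0) \not\equiv w(0) \bmod T$ and $\alpha(\calL_n)$ is a unit. If $m<n$, we can take $\alpha=\alpha_t$ with $\vp(t)=n-m$, and $\ord Y_t = p^{n-m}-1$ by (\ref{distance}). In both cases, $\ord \alpha(\calL_n) = 2(p^{n-m}-1) < e_n-2q_n$. Therefore $d(\chi)/2 = p^{n-m}-1 = e_n \vp(\chi(\tau)-1)-1$.
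\end{proof}

\begin{rema}
Since $\alpha_0$ is fixed by $\ast$, we have $w(0)=-1$. In the setting of Theorem B, the part of total degree $0$ of $\calL^+$ is therefore $F(0)^2 (x_0+x_1)^2/x_0x_1$, so that negative exponents do occur. Its value in the cyclotomic direction $x_0=x_1$ is $(2F(0))^2$. Compare with the factor $2$ in the interpolation formula of \cite{Pol03} at the trivial character.
\end{rema}

\section{Tate--Shafarevich groups}

Let $\Lambda=\OO\dcroc{\Gamma}$ and $\Lambda_n=\OO[\Gamma_n]$, and let $\len$ denote the length of an $\OO$-module. Let $\Phi_n$ be the completion of $K_n$ at $p$, with ring of integers $\OO_n$, maximal ideal $\MM_n$ and different $\mathfrak{d}_n$ over $K_p$. The group $G(\MM_n) = E(\Phi_n) \mathbin{\widehat{\otimes}} \Zp$ is torsion free, and we identify its $\OO$-dual with
\[ M_n = \{ y \in \Phi_n \text{ such that } \Tr_{\Phi_n/K_p}(y \cdot \log_G G(\MM_n)) \subset \OO \}. \]
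If $y \in \Phi_n$ and $\chi$ is a character of $\Gamma_n$, let $\pscal{y|\chi} = \sum_{\gamma \in \Gamma_n} \chi(\gamma) \gamma(y)$. Its valuation only depends on the Galois orbit of $\chi$. The conductor exponent $c(\chi)$ is $j+1$ if $\chi$ has order $p^j>1$. The discriminant of $\Phi_n/K_p$ has valuation $\sum_\chi c(\chi)$, so that $\vp(\mathfrak{d}_n) \leq n+1$.

\begin{lemm}
\label{volume}
We have $p^{2n}\OO_n \subset M_n \subset p^{-n-2}\OO_n$. Let $y$ be an element of $M_n$.
\begin{enumerate}
\item The torsion of $M_n/\Lambda_n y$ is killed by $p^m$ if $m \geq 3n+2+\vp \pscal{y|\chi}$ for all $\chi$ such that $\pscal{y|\chi} \neq 0$.
\item If no $\pscal{y|\chi}$ is zero, then $\len(M_n/\Lambda_n y) = 1+\sum_\chi (\vp \pscal{y|\chi}+c(\chi)/2)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The logarithm maps $G(p\OO_n)$ bijectively onto $p\OO_n$, and $G(\MM_n)$ injectively into $p^{-2n}\OO_n$. This gives the inclusions. If $x \in M_n$ is torsion modulo $\Lambda_n y$, then $x=\mu y$ for some $\mu \in K_p[\Gamma_n]$, which we can take to vanish on the isotypic components where $y$ does. The other values of $\mu$ are the $\pscal{x|\chi}/\pscal{y|\chi}$, and Fourier inversion gives (1).

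The index of $p\OO_n$ is the same in $\log_G G(\MM_n)$ and in $\MM_n$. Hence $M_n$ has the same volume as $\MM_n^{-1}\mathfrak{d}_n^{-1}$, which contains $\OO_n$ with colength $1+\sum c(\chi)$. By the group determinant formula, the discriminant of $\Lambda_n y$ has valuation $2\sum \vp \pscal{y|\chi}$. The relative colength of $\Lambda_n y$ in $\OO_n$ is therefore $\sum (\vp \pscal{y|\chi}-c(\chi)/2)$, and (2) follows.
\end{proof}

We now recall the Iwasawa theory that we need, see \cite{Rub91} and \cite{PR04}. Consider the inverse limits, along the fields $K(E[p^n])$, of the pro-$p$ parts of the following groups: the local units at $p$, the closures of the global and of the elliptic units in them, the Galois group of the maximal abelian extension unramified outside $p$, and the class group. We tensor them over $\Zp$ with $\Hom_\OO(T_pE,\OO)$ and take $\Delta$-invariants. This gives finitely generated $\Lambda$-modules $\calU \supset \calE \supset \calC$, $\calX$ and $\calA$, with the following properties.
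\begin{enumerate}
\item[(a)] The sequence $0 \to \calE \to \calU \to \calX \to \calA \to 0$ is exact, and $\calU$ is free of rank $2$ \cite{Win80}.
\item[(b)] The module $\calE$ has rank $1$, and $\calA$ and $\calE/\calC$ are torsion, with the same characteristic ideal (Theorem 4.1 of \cite{Rub91}).
\item[(c)] By class field theory, $\calU \otimes \Lambda_n$ is dual to $H^1(\Phi_n,E[p^\infty])$, and $\calX \otimes \Lambda_n$ is dual to the Selmer group of $E/K_n$ with no condition at $p$. The dual of the Kummer map is a surjection $\calU \to M_n$. If $N_n$ is its kernel, the dual $X_n$ of $\Sel_{p^\infty}(E/K_n)$ is the quotient of $\calX \otimes \Lambda_n$ by the image of $N_n$.
\item[(d)] If $g$ is the Coleman series of a compatible system of units, consider the series $\sum_{\zeta \in \Delta} (d\log g/dz)(\zeta Z)$. This defines an $\OO$-linear map $u \mapsto F_u$ from $\calU$ to $\calR$. By Wiles' explicit reciprocity law \cite{Wil78}, the image of $u$ in $M_n$ is $\pi^{-n-1}F_u(\omega_n)$, up to a fixed unit.
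\end{enumerate}
The elliptic units $\Lambda_a(\omega_n)$ of \S \ref{hecke} have Coleman series $\Lambda_a(Z)$. They give an element $\xi \in \calC$ such that $F_\xi=12F$. Let $y_n=\pi^{-n-1}F(\omega_n)$ and $X_n' = \calU/(N_n+\Lambda\xi) = M_n/\Lambda_n y_n$. The $y_n$ are compatible under the trace, since $\psi F=F$. Hence $\vp \pscal{y_n|\chi} = v(\chi)$ for all $\chi \neq 1$ on $\Gamma_n$.

\begin{prop}
\label{localsize}
The $\OO$-rank of $X_n'$ is $\bigO(p^n)$, and if $m \geq 9n$, then
\[ \len(X_n'/p^m) = p^{2n+1}/(p^2-1)+\bigO(mp^n). \]
\end{prop}

\begin{proof}
We can assume that $n$ is large. Let $B_n$ be the set of characters of $\Gamma_n$ to which the formula of Theorem A does not apply. It is stable under Galois and has $\bigO(p^n)$ elements. It contains every $\chi$ such that $\vp \pscal{y_n|\chi}>5n+1$.

We first modify $y_n$ at these $\chi$. If $\{b_i\}$ is a basis of $\OO_n$, with dual basis $\{b_i^\ast\} \subset \mathfrak{d}_n^{-1}$, then $\sum_i b_i^\ast \pscal{b_i|\chi}=1$. Hence $\vp \pscal{b_i|\chi} \leq n+1$ for some $i$. We apply to $p^{2n}b_i$ the idempotent of the orbit of $\chi$, multiplied by $q^n$. We get an element of $M_n$ whose resolvents have valuation at most $5n+1$ on this orbit, and vanish elsewhere. Let $y'$ be the sum of these elements, one for each orbit on which $\vp \pscal{y_n|\chi}>5n+1$, and let $y=y_n+y'$.

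All the $\vp \pscal{y|\chi}$ lie between $-n-2$ and $5n+1$, and $\vp \pscal{y|\chi}=v(\chi)$ if $\chi \notin B_n$. By Lemma \ref{volume}, $M_n/\Lambda_n y$ is killed by $p^{8n+3}$, and its length is
\[ \sum_{\chi \notin B_n} (v(\chi)+c(\chi)/2)+\bigO(np^n). \]
We now insert the formula of Theorem A. There are $(p+1)p^{j-1}e_j$ characters of order $p^j$. The terms $\lambda^\pm/e_j$ therefore contribute $\bigO(p^n)$, and each $\vp(\chi(\gamma_i)-1)$ contributes at most $np^n$. Up to $\bigO(p^n)$, the terms $q_j/e_j$ contribute
\[ \sum_{j=1}^n (p+1)p^{j-1}q_j = \frac{p^{2n+1}}{p^2-1}+\bigO(p^n). \]
Finally, $X_n'$ and $M_n/\Lambda_n y$ have the same quotient by the image of $\Lambda_n y'$, and $\Lambda_n y'$ is a free $\OO$-module of rank $\bigO(p^n)$.
\end{proof}

\begin{prop}
\label{compare}
There are maps $X_n' \to X_n$ and $X_n \to X_n'$ whose cokernels are generated over $\OO$ by $\bigO(p^n)$ elements. If $L(E,1)/\Omega$ is a $p$-adic unit, then $X_n \simeq X_n'$.
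\end{prop}

\begin{proof}
By Proposition \ref{sinnott}, $\xi \notin p\,\calU$. The localization of $\calU/\Lambda\xi$ at the prime ideal $p\Lambda$ is therefore torsion free, so that $\calE/\Lambda\xi$ vanishes at $p\Lambda$. By (b), so does $\calA$. Hence the kernel and the cokernel of $\rho : \calU/\Lambda\xi \to \calX$ are killed by some $g \in \Lambda \setminus p\Lambda$. The map $\rho'(x) = g \cdot \rho^{-1}(gx)$ is well defined, and both $\rho\rho'$ and $\rho'\rho$ are multiplication by $g^2$. By (c), $\rho$ and $\rho'$ induce maps between $X_n'$ and $X_n$. Their cokernels are $\Lambda_n/g^2$-modules with a bounded number of generators. The first claim follows, since $k[\Gamma_n]/g^2$ is a quotient of $k\dcroc{x_0,x_1}/(g^2,\MM^{2p^n})$, which has dimension $\bigO(p^n)$.

Now assume that $F(0)$ is a unit. The map $u \mapsto F_u(0)$ is $\Gamma$-invariant, so that $\xi$ is part of a basis of $\calU$, and $\calE=\Lambda\xi$. By the theorem of Coates and Wiles and Theorem A of \cite{Rub87b}, $E(K)$ is finite and $\Sha(E/K)[p]=0$. Hence $X_0=0$. Since $\calA \otimes \Lambda_0$ is a quotient of $X_0$, Nakayama's lemma gives $\calA=0$, and $\rho$ is an isomorphism.
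\end{proof}

\begin{proof}[Proof of Theorem C]
By Propositions \ref{localsize} and \ref{compare}, $X_n$ has rank $\bigO(p^n)$ and, since $\#k=p^2$,
\[ \log_p \# (X_n/p^m) = 2p^{2n+1}/(p^2-1)+\bigO(mp^n). \]
The group $\Sel_{p^\infty}(E/K_n)$ is isomorphic to the direct sum of $\Sha(E/K_n)[p^\infty]$ and of the divisible group $E(K_n) \otimes \Qp/\Zp$, whose corank is $\bigO(p^n)$. This gives the first formula. If $L(E,1)/\Omega$ is a unit, then Theorem B and Lemma \ref{volume} show that the torsion of $X_n = X_n'$ is killed by $p^{9n}$ for $n \gg 0$. This torsion is dual to the quotient of $\Sha(E/K_n)[p^\infty]$ by its maximal divisible subgroup, and we take $m=9n$.
\end{proof}

\end{document}
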